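# Iterated I-projections: a sharp convergence criterion, and proportional fitting without regularity assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bhattacharya (2006) studied Dykstra's algorithm for the I-projection onto an intersection of closed convex sets of probability measures. His convergence theorem assumes three uniform bounds on the iterates. We remove two of them and replace the third by a much weaker growth condition, which we show is optimal. For constraints defined by submodular set functions, including fixed marginals and marginal stochastic orders, the condition holds automatically. In particular, iterative proportional fitting converges in relative entropy and in total variation whenever the problem has a feasible point of finite entropy. This holds for any reference measure and any finite number of marginals. In contrast, alternating I-projections onto two general closed linear families can converge to the wrong limit.

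## 1. Introduction

### 1.1 The algorithm

Let $Q$ be a probability measure on an arbitrary measurable space $(\Omega,\mathcal F)$. Let $\mathcal C_1,\dots,\mathcal C_t$ be convex sets of probability measures, closed in the total variation norm $\|\cdot\|$, and put $\mathcal C=\bigcap_i\mathcal C_i$. Write $I(P|S)=\int\log(dP/dS)\,dP$ if $P\ll S$, and $I(P|S)=\infty$ otherwise. Throughout we assume
$$I^*:=\inf_{P\in\mathcal C}I(P|Q)<\infty .$$
The unique minimizer $P^*$ is the I-projection of $Q$ onto $\mathcal C$.

Step $i$ of cycle $n$ receives the index $k=(n-1)t+i$. We put $\mathcal C_k=\mathcal C_i$ and $J_n=\{(n-1)t+1,\dots,nt\}$. The algorithm of [1] starts from $P_0=Q$ and $z_k=0$ for $k\le0$, and sets
$$dS_k=e^{-z_{k-t}}\,dP_{k-1},\qquad P_k=\text{the I-projection of }S_k\text{ onto }\mathcal C_k,\qquad z_k=\log\frac{dP_k}{dS_k}. \tag{1}$$
The measure $S_k$ is σ-finite and equivalent to $P_{k-1}$.

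We call the algorithm **well posed** if every step has a solution $P_k\in\mathcal C_k$, $P_k\ll S_k$, satisfying the optimality condition
$$z_k\in L^1(P_k),\qquad \int z_k\,dP\ \ge\ c_k:=\int z_k\,dP_k\quad\text{for all }P\in\mathcal C_k,\ P\ll P_{k-1}. \tag{W}$$
The inequality includes the requirement that $z_k^-=\max(-z_k,0)$ be $P$-integrable. For such $P$, (W) gives $P\ll P_k$ and $I(P|S_k)\ge I(P|P_k)+c_k$. So (W) implies that $P_k$ is the unique I-projection.

Well-posedness is part of the framework of [1]. There the dual solutions $y_k=z_k-c_k$ are assumed to exist in the dual cones of the sets $\mathcal C_k$; see Lemma 3.3 and Theorem 3.1 of that paper.

We say that the algorithm **converges** if
$$I(P^*|P_k)\to0,\qquad \|P_k-P^*\|\to0,\qquad \sum_{k\in J_n}I(P_k|S_k)\to I^*. \tag{2}$$

### 1.2 Previous results

On finite spaces, convergence is due to Csiszár [2] for linear families and to Dykstra [3] and Winkler [4] for convex sets. On general spaces, Theorem 3.1 of [1] states (2) under three further hypotheses:

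- **(A)** $\sup_kS_k(\Omega)<\infty$;
- **(B)** $\sup_k\int\log(dS_k/dQ)\,dP_k<\infty$;
- **(U)** the dual solutions $y_k$ are uniformly integrable.

I know of no later improvement for general convex sets. Remark 3.4 of [1] records the infinite-dimensional version of Csiszár's theorem as unsolved.

For fixed marginals, (1) is the iterative proportional fitting procedure (IPFP), also called Sinkhorn's algorithm. Its convergence on general spaces is a long-standing conjecture, which Rüschendorf [5] verified under regularity conditions. Later results include the following.

- For two marginals and $dQ\propto e^{-c}\,d(\mu_1\otimes\mu_2)$, Nutz and Wiesel [6] proved convergence in total variation when $c\ge0$ is continuous and $e^{\beta c}\in L^1(\mu_1\otimes\mu_2)$ for some $\beta>0$. Ghosal and Nutz [7] obtained rates under conditions on the cost and the marginals.
- For several marginals and bounded costs, see Di Marino and Gerolin [8] and Carlier [9]. Eckstein and Lakhal [10] obtained exponential rates for general linear constraints, under hypotheses that include closedness of the sum of the constraint spaces.
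- For general reference measures and push-forward constraints, Shi and Estep [11] proved convergence when the reweighting factors are uniformly bounded and their accumulated logarithms are uniformly integrable. Jiang et al. [12], in their November 2026 revision, assume an asymptotic entropy-consistency condition on the iterates.

### 1.3 New results

Define
$$V_n=\sum_{k\in J_n}\int (z_k^-)^2\,dP_k\in[0,\infty],\qquad M_n=\max_{k\in J_n}S_k(\Omega).$$

**Theorem 1.** *If the algorithm is well posed and*
$$\sum_{n\ge1}\frac1{1+V_n}=\infty, \tag{3}$$
*then it converges. Moreover $V_n\le t\log^2(e+M_n)$. Hence (B) and (U) can be deleted, and (A) can be weakened to $\log M_n=O(\sqrt{n\log n})$.*

Call a set of probability measures **submodular** if it has the form
$$\{P:\ P(A)\le\rho(A)\text{ for all }A\in\mathcal L\},$$
where $\mathcal L\subset\mathcal F$ is closed under pairwise unions and intersections, and $\rho:\mathcal L\to\mathbb R$ satisfies $\rho(A\cup B)+\rho(A\cap B)\le\rho(A)+\rho(B)$. Such a set is convex and closed. Examples are:

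- a single measure $\mu$, with $\mathcal L=\mathcal F$ and $\rho=\mu$;
- the measures stochastically larger than $\mu$ on a partially ordered space, with $\mathcal L$ the measurable lower sets and $\rho=\mu$;
- total variation balls, with $\rho=\mu+\text{const}$;
- bands $\alpha\le P\le\beta$ between finite measures, with $\rho(A)=\alpha(A)+\min\{(\beta-\alpha)(A),\,1-\alpha(\Omega)\}$.

A feasible submodular constraint on the law $X_\#P$ of a measurable map $X$ is also a submodular constraint on $P$. To see this, use $\rho'(A)=\inf\{\rho(B):X^{-1}B=A\}$ on $X^{-1}\mathcal L$. In particular, the marginal stochastic orders of [1, Section 4] are submodular.

**Theorem 2.** *If every $\mathcal C_i$ is submodular, then the sole assumption $I^*<\infty$ implies that the algorithm is well posed, that $V_n\le2nI^*$, and that the algorithm converges.*

**Corollary 3 (IPFP).** *Let $X_1,\dots,X_t$ be measurable maps into arbitrary measurable spaces. Suppose that some $P$ with $I(P|Q)<\infty$ satisfies $(X_i)_\#P=\mu_i$ for all $i$. Then the iterates*
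$$P_0=Q,\qquad dP_k=\frac{d\mu_i}{d(X_i)_\#P_{k-1}}(X_i)\,dP_{k-1}\qquad(k\equiv i \bmod t)$$
*are well defined, and $I(P^*|P_k)\to0$ and $\|P_k-P^*\|\to0$.*

The hypothesis of the corollary is exactly what is needed for $P^*$ to exist. The marginals may overlap, and $Q$ may be singular with respect to product measures.

**Theorem 4.** *There are examples of the following two kinds, with $\Omega$ countable, $t=2$ and $I^*<\infty$.*

*(a) Each $\mathcal C_i$ is a linear family defined by countably many constraints $\int f\,dP=0$ with bounded $f$. The alternating I-projections exist and converge in total variation to a point of $\mathcal C$ different from $P^*$.*

*(b) Let $v_n\ge1$ be any nondecreasing sequence with $\sum1/v_n<\infty$. The algorithm is well posed, every $S_k$ is finite, (B) and (U) hold, and $V_n=O(v_n)$. Yet $P_k$ converges in total variation to a point of $\mathcal C$ different from $P^*$.*

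Thus, for nondecreasing $v_n\ge 1$, the bound $V_n=O(v_n)$ guarantees convergence **if and only if** $\sum1/v_n=\infty$.

Part (a) shows that Csiszár's theorem does not extend even to countable spaces. For linear families, [1] notes that (A) becomes trivial if $S_k$ is replaced by $P_{k-1}$. In this paper (A) always refers to the measures $S_k$ of (1), so part (a) is consistent with Theorem 1.

### 1.4 Standard facts

We use Csiszár's projection theorem [2] in the following form. Let $S$ be a finite nonzero measure, and let $\mathcal D$ be a closed convex set containing some $P$ with $I(P|S)<\infty$. Then the I-projection $R$ of $S$ onto $\mathcal D$ exists uniquely, and
$$I(P|S)\ge I(P|R)+I(R|S)\qquad(P\in\mathcal D). \tag{4}$$
We also use lower semicontinuity of $I(\cdot|S)$, Pinsker's inequality $\|P-R\|^2\le2I(P|R)$, and the Hellinger bound $\int(\sqrt{dP}-\sqrt{dR})^2\le I(P|R)$.

## 2. Proof of Theorem 1

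Put $c_j=0$ for $j\le 0$, and
$$p_k=\frac{dP_k}{dQ},\qquad\Delta_k=\log\frac{dP_k}{dP_{k-1}},\qquad e_k=I(P_k|P_{k-1}),\qquad d_k=\sum_{j=k-t+1}^kc_j .$$
By (1), $P_k$-almost surely,
$$z_k=z_{k-t}+\Delta_k,\qquad \log p_k=\sum_{j=k-t+1}^kz_j. \tag{5}$$

The first lemma is the usual monotonicity of the algorithm; compare [1, Lemmas 3.4 and 3.5].

**Lemma 5.** *Suppose (W) holds at steps $1,\dots,k$. Then $c_k\ge0$, $d_k\ge d_{k-1}+e_k$, and*
$$I^*=I(P^*|P_k)+\sum_{j=k-t+1}^k\int z_j\,dP^*\ \ge\ I(P^*|P_k)+d_k. \tag{6}$$
*Every term in the sum is nonnegative.*

*Proof.* For $k>t$, condition (W) at step $k-t$ applies to $P_k$. Hence
$$c_k=e_k+\int z_{k-t}\,dP_k\ge e_k+c_{k-t}.$$
This is also true for $k\le t$, and it gives the first two claims.

By (W), $P^*\ll P_{j-1}$ implies $P^*\ll P_j$. Inductively, $P^*\ll P_k$ and $\int z_j\,dP^*\ge c_j\ge0$ for $j\le k$. Now integrate
$$\log\frac{dP^*}{dQ}=\log\frac{dP^*}{dP_k}+\sum_{j=k-t+1}^kz_j$$
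against $P^*$. This is legitimate because every term has an integrable negative part. ∎

For a well-posed algorithm, therefore,
$$d_k\uparrow d_\infty\le I^*,\qquad\sum_ke_k\le I^*. \tag{7}$$
By (6) and Pinsker's inequality, all of (2) follows once we show $d_\infty\ge I^*$.

The main idea is to estimate the entropy of the pointwise minimum of the densities in one cycle. We will need no entropy bound on the iterates themselves.

**Lemma 6.** *Let $w_n=\min_{j\in J_n}p_j$ and $E_n=\sum_{j\in J_n}e_j$. Then $\|p_j-w_n\|_{L^1(Q)}\le2\sqrt{tE_n}$ for $j\in J_n$. If $V_n<\infty$, then*
$$\int w_n\log w_n\,dQ\le d_{nt}+2t\sqrt{E_nV_n}. \tag{8}$$

*Proof.* Write $w=w_n$ and fix $j\in J_n$. Pointwise,
$$0\le\sqrt{p_j}-\sqrt w\le\sum_{k\in J_n}\big|\sqrt{p_k}-\sqrt{p_{k-1}}\big| .$$
The Hellinger bound therefore gives $\int(\sqrt{p_j}-\sqrt w)^2\,dQ\le tE_n$. Also $p_j-w\le2\sqrt{p_j}\,(\sqrt{p_j}-\sqrt w)$. By Cauchy–Schwarz, for every measurable $f\ge0$,
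$$\int f\,(p_j-w)\,dQ\le2\sqrt{tE_n}\,\|f\|_{L^2(P_j)}. \tag{9}$$
Taking $f=1$ proves the first claim.

Since $0\le w\le p_j$, the function $z_j$ is integrable against $w\,dQ$. Applying (9) to $f=z_j^-$ gives
$$\int z_jw\,dQ=c_j-\int z_j(p_j-w)\,dQ\le c_j+2\sqrt{tE_n}\,\|z_j^-\|_{L^2(P_j)} .$$
On $\{w>0\}$ we have $\log w\le\log p_{nt}=\sum_{j\in J_n}z_j$, by (5). Summing over $j\in J_n$ and using Cauchy–Schwarz once more gives (8). ∎

*Proof of Theorem 1.* We select good cycles by a summability argument, in the spirit of Boyle and Dykstra's Hilbert space proof [13]. Since $\sum E_n<\infty$, condition (3) forces $\liminf_n E_n(1+V_n)=0$, where $n$ ranges over the indices with $V_n<\infty$. Pass to a subsequence along which $E_n(1+V_n)\to0$.

By (8), $\limsup\int w_n\log w_n\,dQ\le d_\infty$ along this subsequence. So these $w_n$ are uniformly integrable. By the Dunford–Pettis theorem, a further subsequence converges weakly in $L^1(Q)$ to some $w$.

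By Lemma 6, for each $i$ the densities $p_{(n-1)t+i}$ have the same weak limit $w$. The densities of the members of $\mathcal C_i$ dominated by $Q$ form a convex norm-closed subset of $L^1(Q)$, which is therefore weakly closed. Hence $w\,dQ\in\mathcal C$. Entropy is convex and lower semicontinuous, so it is weakly lower semicontinuous, and
$$I^*\le\int w\log w\,dQ\le d_\infty .$$
This proves (2) for the whole sequence.

Finally, $z_k^-\le\log(e+e^{-z_k})$ and $\int e^{-z_k}\,dP_k\le S_k(\Omega)$. The function $x\mapsto\log^2(e+x)$ is increasing and concave on $[0,\infty)$. Jensen's inequality gives $V_n\le t\log^2(e+M_n)$. If $\log M_n=O(\sqrt{n\log n})$, then $V_n=O(n\log n)$, and (3) holds. ∎

**Remark.** The dual iterates converge too. With $y^*=\log(dP^*/dQ)-I^*$,
$$\exp\Big(\sum_{j\in J_n}y_j\Big)=e^{-d_{nt}}p_{nt}\to e^{y^*}\quad\text{in }L^1(Q).$$
The function $y^*$ attains the dual value $\log\int e^{y^*}dQ=-I^*$. By (4), it satisfies $\int y^*dP\ge0$ for every $P\in\mathcal C$ with $I(P|Q)<\infty$.

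## 3. Submodular constraints

For a measurable function $r\ge0$, write $P\succeq_rR$ if
$$P(r\le s)\le R(r\le s)\quad\text{for all }s\ge0 .$$
That is, $r$ is stochastically larger under $P$ than under $R$. Equivalently, $\int\varphi(r)\,dP\le\int\varphi(r)\,dR$ for all bounded continuous nonincreasing $\varphi$. The second form and bounded convergence give a closure property:

> **(L)** Let $\nu$ be a finite measure dominating $P$ and $R$. If $r_\alpha\to r$ in $\nu$-measure, $\|R_\alpha-R\|\to0$, and $P\succeq_{r_\alpha}R_\alpha$ for all $\alpha$, then $P\succeq_rR$.

The next lemma is a form of the least-favourable-distribution property of Huber and Strassen [14]. Its finite case uses the standard tight-set argument for submodular functions; compare Fujishige [15]. We give a proof that needs no topology and no continuity of $\rho$.

**Lemma 7.** *Let $\mathcal D$ be submodular, and let $S$ be a finite measure with $\inf_{\mathcal D}I(\cdot|S)<\infty$. Let $R$ be the I-projection of $S$ onto $\mathcal D$, and $r=dR/dS$. Then $P\succeq_rR$ for every $P\in\mathcal D$ with $P\ll S$.*

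*Proof.* **Finite $\mathcal L$.** The constraints involve only the masses of the atoms of the finite algebra generated by $\mathcal L$. By Jensen's inequality, $r$ is $S$-a.e. constant on each atom. Replace $P$ by the measure that has the same atom masses and is proportional to $S$ on each atom. This does not change the claim, and it makes $I(P|S)$ finite. By (4), $P\ll R$. So only the atoms charged by $R$ matter, and $a,b$ below range over these atoms.

Call $A\in\mathcal L$ *tight* if $R(A)=\rho(A)$. If $A$ and $B$ are tight, then
$$R(A\cup B)+R(A\cap B)=\rho(A)+\rho(B)\ge\rho(A\cup B)+\rho(A\cap B),$$
so $A\cup B$ and $A\cap B$ are tight.

Suppose $r(a)<r(b)$. Moving a small mass from $b$ to $a$ strictly decreases $I(\cdot|S)$, because the derivative is $\log r(a)-\log r(b)<0$. Every such small move must therefore violate one of the finitely many constraints. Hence some tight set $A_{ab}$ contains $a$ and is disjoint from $b$.

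Fix $s$. The claim is trivial if $R(r\le s)\in\{0,1\}$. Otherwise the set
$$A=\bigcup_{a:\,r(a)\le s}\ \bigcap_{b:\,r(b)>s}A_{ab}$$
is tight and equals $\{r\le s\}$ up to an $R$-null set. Thus
$$P(r\le s)=P(A)\le\rho(A)=R(A)=R(r\le s).$$

**General $\mathcal L$.** The finite sublattices $\alpha$ of $\mathcal L$ form a directed family with union $\mathcal L$. Let $\mathcal D_\alpha\supset\mathcal D$ be defined by the constraints in $\alpha$, and let $R_\alpha$ be the I-projection of $S$ onto $\mathcal D_\alpha$. The numbers $I(R_\alpha|S)$ increase with $\alpha$ and are at most $I(R|S)$. For $\alpha\subset\beta$, (4) gives
$$I(R_\beta|R_\alpha)\le I(R_\beta|S)-I(R_\alpha|S).$$
So $(R_\alpha)$ is a Cauchy net in total variation. Its limit lies in every $\mathcal D_\alpha$ and has entropy at most $I(R|S)$, so the limit is $R$. Thus $dR_\alpha/dS\to r$ in $L^1(S)$. The finite case and (L) complete the proof. ∎

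### Proof of Theorem 2

**Well-posedness.** We construct $P_k$ inductively so that $z_k\in L^1(P_k)$ and
$$P\succeq_{\exp z_k}P_k\qquad\text{for all }P\in K_k:=\{P\in\mathcal C_k:P\ll P_{k-1}\}. \tag{10}$$
These two properties imply (W). The measure $S_k$ may be infinite, so we truncate before applying Lemma 7.

Assume the earlier steps have been constructed. Put $h=z_{k-t}$, $h_N=\max(h,-N)$ and $dS^N=e^{-h_N}dP_{k-1}$. Each $S^N$ is finite. If $k>t$, then (10) at step $k-t$ gives
$$0\le\int(h_N-h)\,dP\le\eta_N:=\int(h_N-h)\,dP_{k-t}\qquad(P\in K_k),$$
and $\eta_N\to0$. If $k\le t$, then $h=0$ and we take $\eta_N=0$. On $K_k$ define
$$F(P)=I(P|P_{k-1})+\int h\,dP,\qquad F_N(P)=I(P|P_{k-1})+\int h_N\,dP=I(P|S^N).$$
For $M\ge N$ we have $F\le F_M\le F_N\le F+\eta_N$. Also $F(P^*)\le I^*$, by (6) at step $k-1$. Hence $S^N$ has an I-projection $R_N$ onto $\mathcal C_k$.

For $M\ge N$,
$$F_N(R_M)\le F_M(R_M)+\eta_N\le F_M(R_N)+\eta_N\le F_N(R_N)+\eta_N .$$
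By (4), $I(R_M|R_N)\le\eta_N$. So $R_N$ converges in total variation to a member of $K_k$, which we call $P_k$. By lower semicontinuity,
$$F(P_k)\le F_N(P_k)\le F_N(R_N)+\eta_N<\infty .$$
Both $\Delta_k$ and $h$ have $P_k$-integrable negative parts, so $z_k=\Delta_k+h\in L^1(P_k)$. Moreover,
$$\frac{dR_N}{dS^N}=e^{h_N}\frac{dR_N}{dP_{k-1}}\longrightarrow e^{z_k}\quad\text{in }P_{k-1}\text{-probability}.$$
Lemma 7 and (L) now give (10). This completes the induction.

**Growth of $V_n$.** The inequality $(x^-)^2\le2(e^{-x}-1+x)$ holds for all real $x$. Since $\int e^{-\Delta_k}dP_k\le1$, it gives
$$\int(\Delta_k^-)^2\,dP_k\le2e_k .$$
Put $N_k=\|z_k^-\|_{L^2(P_k)}$, with $N_k=0$ for $k\le0$. Apply (10) at step $k-t$ to $P=P_k$. This gives $\|z_{k-t}^-\|_{L^2(P_k)}\le N_{k-t}$. By (5) and Minkowski's inequality,
$$N_k\le N_{k-t}+\sqrt{2e_k}.$$
For $k\in J_n$, iteration and Cauchy–Schwarz give
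$$N_k^2\le2n\sum_{l\le k,\ l\equiv k\ (\mathrm{mod}\ t)}e_l .$$
Summing over $k\in J_n$ and using (7), we obtain $V_n\le2nI^*$. The harmonic series diverges, so Theorem 1 applies. ∎

### Proof of Corollary 3

The sets $\mathcal C_i=\{P:(X_i)_\#P=\mu_i\}$ are submodular. It remains to identify (1) with the IPFP.

Suppose inductively that $z_{k-t}$ is a function of $X_i$, where $k\equiv i$. Then $\int z_{k-t}\,dP=c_{k-t}$ for all $P\in K_k$. So $P_k$ minimizes $I(\cdot|P_{k-1})$ over $\mathcal C_i$, with finite value $e_k$. By the conditional Jensen inequality given $X_i$, this minimizer is the IPFP update. Hence $z_k=z_{k-t}+\Delta_k$ is again a function of $X_i$. ∎

## 4. Proof of Theorem 4

In this section $t=2$, congruences are modulo 2, and $\langle P,f\rangle=\int f\,dP$.

### 4.1 A reduction

Call $(P_l)_{l\ge0}$ a *path* if it is a sequence of strictly positive probability vectors on a countable set, it converges in total variation to some $P_\infty$, and each $\Delta_l=\log(P_l/P_{l-1})$ is bounded. For a path define
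$$z_l=\sum_{1\le s\le l,\ s\equiv l}\Delta_s,\qquad g(k,l)=\langle P_k-P_l,z_l\rangle .$$
Here and below $l\ge1$, and either $k\ge1$ with $k\equiv l$, or $k=\infty$.

Suppose that $g\ge0$. Let $\mathcal C_1,\mathcal C_2$ be closed convex sets with $P_l\in\mathcal C_l$ and $\langle P-P_l,z_l\rangle\ge0$ for all $P\in\mathcal C_l$. The closed convex hulls of the odd terms and of the even terms ($l\ge1$) are one such choice. Then the path is the output of the well-posed algorithm started at $Q=P_0$. Every $S_l$ is finite, and $P_\infty\in\mathcal C$.

Suppose in addition that
$$I(P_\infty|P_0)<\infty,\qquad\liminf_l\big[I(P_\infty|P_l)+g(\infty,l)\big]>0. \tag{11}$$
By (5), for $l\ge2$,
$$I(P_\infty|Q)-d_l=I(P_\infty|P_l)+g(\infty,l)+g(\infty,l-1).$$
So $d_\infty<I(P_\infty|Q)$. It follows that $d_\infty<I^*$. Indeed, if $d_\infty=I^*$, then (6) gives $P_\infty=P^*$, and hence $d_\infty=I(P_\infty|Q)$.

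We convert this gap into a wrong limit by adjoining one point $*$. Set
$$Q'=\tfrac12(Q+\delta_*),\qquad\mathcal C_i'=\{aP+(1-a)\delta_*:P\in\mathcal C_i,\ 0\le a\le1\},\qquad P_l'=\frac{e^{-d_l}P_l+\delta_*}{e^{-d_l}+1}.$$
The sets $\mathcal C_i'$ are closed and convex. Since $d_l-d_{l-1}=c_l-c_{l-2}$, the new path has
$$z_l'=(z_l-c_l)1_\Omega+\kappa_l$$
with constants $\kappa_l\in[0,\log2]$. So it satisfies (W) for the sets $\mathcal C_i'$.

For $P'=aP+(1-a)\delta_*$,
$$I(P'|Q')=aI(P|Q)+a\log a+(1-a)\log(1-a)+\log2 .$$
Hence the I-projection of $Q'$ onto $\mathcal C_1'\cap\mathcal C_2'$ gives the point $*$ mass $1/(1+e^{-I^*})$. The limit of $P'_l$ gives it the different mass $1/(1+e^{-d_\infty})$.

This extension preserves bounded linear constraints, by extending each $f$ by zero. It also preserves the bounds
$$V_n=O(v_n),\qquad\sup_lI(P_l|Q)<\infty,\qquad\sup_l\langle Q,z_l^2\rangle<\infty. \tag{12}$$
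The last two bounds imply (B) and (U), because $0\le c_l\le I^*$. It therefore suffices to construct suitable paths satisfying $g\ge0$ and (11).

### 4.2 Part (a): two linear families

Let $\Omega$ be a disjoint union of three-point blocks $B_0,B_1,\dots$. Let $\pi$ give each point of $B_k$ the mass $m_k=2^{-k}/6$, and put $\varepsilon_k=2^{-k-2}$. For numbers $\theta_k\in(0,1)$ chosen below, define
$$\frac{dP_k}{d\pi}=\begin{cases}(1-\theta_k,\ 1+\theta_k,\ 1)&\text{on }B_k,\\ (\varepsilon_{k-1},\ \varepsilon_{k-1},\ 3-2\varepsilon_{k-1})&\text{on }B_{k-1}\text{, if }k\ge1,\\ 1&\text{elsewhere.}\end{cases}$$
This is a path with $P_\infty=\pi$ and $I(\pi|P_0)<\infty$.

Put $\Lambda(\theta)=-\log(1-\theta^2)$ and $\Phi(\theta)=\theta\log\frac{1+\theta}{1-\theta}$. Then $\Phi$ maps $(0,1)$ bijectively onto $(0,\infty)$, and $\Lambda\ge\Phi-\log4$.

Let $\Gamma(k,l)=\langle P_k-\pi,\log(P_l/\pi)\rangle$. This vanishes when $|k-l|\ge2$, because the supports are disjoint. Direct calculation gives
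$$\Gamma(k,k+1)=0,\qquad\Gamma(k+1,k)=m_k(1-\varepsilon_k)\Lambda(\theta_k),$$
$$\Gamma(k+1,k+1)=2m_k(1-\varepsilon_k)\log\frac{3-2\varepsilon_k}{\varepsilon_k}+m_{k+1}\Phi(\theta_{k+1}).$$
We make the last two quantities equal by the recursion
$$\Phi(\theta_{k+1})=2(1-\varepsilon_k)\Big[\Lambda(\theta_k)-2\log\frac{3-2\varepsilon_k}{\varepsilon_k}\Big].$$

To see that the recursion can always be continued, put $a_k=2^{-k}\Phi(\theta_k)$ and $\gamma_k=2^{1-k}\log(6/\varepsilon_k)$. The prescribed value of $a_{k+1}$ is at least $(1-\varepsilon_k)a_k-\gamma_k$. We have $\prod(1-\varepsilon_k)\ge\frac12$ and $\sum\gamma_k<\infty$. So the choice $a_0=2+2\sum\gamma_k$ gives $a_k\ge1$ for every $k$.

For all $k,l\ge1$ with $k\equiv l$, we now have
$$\langle P_k-\pi,\Delta_l\rangle=\Gamma(k,l)-\Gamma(k,l-1)=0 .$$
Define the linear families
$$\mathcal C_i=\{P:\langle P,\Delta_l\rangle=\langle\pi,\Delta_l\rangle\text{ for all }l\ge1,\ l\equiv i\}.$$
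Then $P_k\in\mathcal C_k$, and $\langle P-P_k,z_k\rangle=0$ for all $P\in\mathcal C_k$. For such $P$ we also have $I(P|P_{k-1})=I(P|P_k)+I(P_k|P_{k-1})$. Thus $P_k$ is the plain I-projection of $P_{k-1}$ onto $\mathcal C_k$. The same is true after adjoining $*$, since $\langle P',z'_{k-2}\rangle$ is constant on $\mathcal C_k'$.

Finally, $P_k$ and $\pi$ give each block the same mass, so each block contributes a nonnegative amount to $I(\pi|P_k)$. Hence
$$I(\pi|P_k)\ge m_k\Lambda(\theta_k)\ge\tfrac16\big(1-2^{-k}\log4\big).$$
This proves (11), and part (a) follows. ∎

### 4.3 Part (b): optimality of condition (3)

We combine paths on disjoint sets, using weights that do not depend on $l$. On each piece, $z_l$ is then the function computed from that piece alone. So $g(k,l)$, $\langle P_l,z_l^2\rangle$, $\langle P_0,z_l^2\rangle$ and $I(P_l|P_0)$ are weighted sums over the pieces. The first piece creates the gap in (11), and the others enforce $g\ge0$.

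**Step 1: the main piece.** For $j\ge1$ put $T_j=2\,\#\{n:v_n<2^j\}+10j$. Then $T_{j+1}\ge T_j+10$, and
$$\sum_j2^{-j}T_j\le4\sum_n\frac1{v_n}+20<\infty .$$
Also, $l\ge T_j$ implies $v_{\lceil l/2\rceil}\ge2^j$. Call the time interval $[T_j,T_{j+1})$ *stage $j$*.

On the set $\{0\}\cup\{(j,\sigma):j\ge1,\ \sigma=\pm1\}$, define
$$8P_l(j,\sigma)=\begin{cases}2^{-j}\big(2+\sigma(-1)^l\big)&\text{if $l$ is in stage }j,\\ 8^{-j}\exp(-2^j)&\text{if }l\in\{T_j-4,T_j-3\}\text{ and }(-1)^l=\sigma,\\ 8^{-j}&\text{otherwise.}\end{cases}$$
The point $0$ carries the remaining mass, which is at least $\frac12$. This is a path with $P_\infty=P_0$. Since $\sum_l\|P_l-P_{l-1}\|=O(\sum_j2^{-j}T_{j+1})<\infty$, the values $z_l(0)$ are bounded.

The second line of the definition produces an increment $-2^j$ of $\log P_l(j,\sigma)$, followed by an increment $+2^j$. All other increments at $(j,\sigma)$ have total absolute value $O(T_{j+1})$, which is $O(2^j)$. Hence $|z_l(j,\sigma)|=O(2^j)$ for all $l$, and
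$$z_l(j,\sigma)=-\sigma(-1)^l2^j+O(T_{j+1})\qquad(l\ge T_j-2).$$

Let $k$ be in stage $j$. The measure $P_k-P_\infty$ has size $O(2^{-j})$ at $0$ and at $(j,\pm1)$, has size $O(8^{-j})$ at $(j+1,\pm1)$, and vanishes elsewhere. So $\langle P_k-P_\infty,z_l\rangle$ is bounded uniformly in $k$ and $l$, and
$$\langle P_k-P_\infty,z_l\rangle=-\tfrac14+O(2^{-j}T_{j+1})\qquad(k\text{ in stage }j,\ l\equiv k,\ l\ge T_j-2).$$
Furthermore, $P_{l+2}=P_l$ for all but six values of $l$ in each stage. Writing $g_1$ for the function $g$ of this piece, we conclude that
$$g_1\text{ is bounded},\qquad g_1(\infty,l)\to\tfrac14,\qquad\sum_l|g_1(l+2,l)|<\infty. \tag{13}$$
The same bounds give $\langle P_l,z_l^2\rangle=O(2^j)=O(v_{\lceil l/2\rceil})$ in stage $j$. They also give $\langle P_0,z_l^2\rangle=O(1)$ and $I(P_l|P_0)=O(1)$.

**Two-point pieces.** All remaining pieces have the form $P_l=(x_l,1-x_l)$ with $x_l\le\frac12$. Put $\zeta_l=z_l(1)-z_l(2)$, $\zeta_0=0$ and $\operatorname{logit}x=\log\frac x{1-x}$. Then
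$$\operatorname{logit}x_l=\operatorname{logit}x_0+\zeta_l+\zeta_{l-1},\qquad g(k,l)=(x_k-x_l)\zeta_l,\qquad|z_l(2)|\le2\sum_s|x_s-x_{s-1}|. \tag{14}$$
Such a piece can be specified either by $(x_l)$, or by $x_0$ and $(\zeta_l)$.

**Step 2: the pairs $(l+2,l)$ and $(\infty,l)$.** Set $x_2=\frac14$ and
$$x_{l+1}-x_l=\lambda\big(|g_1(l+2,l)|+2^{-l}\big)\qquad(l\ge2),$$
where $\lambda>0$ is chosen so that $x_\infty=\frac12$. Choose $x_0<x_1<x_2$ so that the first two increments of $\operatorname{logit}x_l$ both equal a constant $L>0$. The sequence $\zeta_l$ is then bounded, and $\zeta_l\ge L$ for all $l\ge1$.

Let $g_2$ be the function $g$ of this piece, and put $G=g_1+g_2$. By (13) and (14), we can fix $L$ so large that
$$G(l+2,l)>0\ \text{ and }\ G(\infty,l)\ge\tfrac18\ \text{ for all }l,\qquad G(k,1)\ge\tfrac18\ \text{ for all odd }k\ge3 .$$
The function $G$ is bounded.

For each $k\ge 1$, let $s_k$ be the largest $s\in[1,k+1]$ with $s\not\equiv k$ such that
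$$G(k,l)\ge\tfrac1{10}\quad\text{whenever }l<s,\ l\equiv k,\ l\ne k .$$
The value $s=1$ qualifies for even $k$, and $s=2$ qualifies for odd $k$. For fixed $l$ we have $G(k,l)\to G(\infty,l)$ as $k\to\infty$. Hence $s_k\to\infty$.

**Step 3: the remaining pairs.** For each $m\ge1$ we add a two-point piece with a large parameter $H=H_m$. Put $x_0=H^{-3}$ and
$$b=\operatorname{logit}H^{-1/2}-\operatorname{logit}H^{-3}=O(\log H).$$
Set $\zeta_m=b$. For $l\ne m$, set
$$\zeta_l=\begin{cases}0&\text{if }l<s_m\text{ or }l\in\{m-2,m-1\},\\(-1)^{l-m}H&\text{otherwise.}\end{cases}$$
Because $s_m\not\equiv m$ and $s_m\le m+1$, the sum $\zeta_l+\zeta_{l-1}$ equals $b$ at $l=m$ and $b-H$ at $l=m+1$. It equals $0$ or $-H$ for $l<m$, and $0$ for $l\ge m+2$. For large $H$, therefore,
$$x_m=H^{-1/2},\qquad x_l\le H^{-3}\ \ (l\ne m),\qquad x_l=x_0\ \ (l\ge m+2).$$
By (14), the function $g^{(m)}$ of this piece has the following properties.

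1. $g^{(m)}\ge-\max(H^{-2},\,bH^{-1/2})$ everywhere.
2. $g^{(m)}(l+2,l)=0$ for $l\ge m+2$.
3. $g^{(m)}(m,l)\ge H^{1/2}-H^{-2}$ for $l\ge s_m$, $l\equiv m$, $l\notin\{m-2,m\}$.

In addition, $\langle P_l,z_l^2\rangle$, $\langle P_0,z_l^2\rangle$ and $I(P_l|P_0)$ tend to $0$ as $H\to\infty$, uniformly in $l$. Choose $H_m$ so large that these three quantities are at most $1$, and that
$$g^{(m)}\ge-\min\Big\{\tfrac1{20},\ \min_{l\le m+1}G(l+2,l)\Big\},\qquad2^{-m}\big(H_m^{1/2}-H_m^{-2}\big)\ge1+\sup|G| .$$

**Step 4: assembly.** Give weight $\frac13$ to each of the pieces from Steps 1 and 2, and weight $2^{-m}/3$ to the $m$-th piece from Step 3. Since $s_m\to\infty$, each $\Delta_l$ has finite support. So the result is a path, and
$$3g=G+\sum_m2^{-m}g^{(m)} .$$
Trivially $g(l,l)=0$. The other pairs fall into four cases.

- If $k=l+2$, then $g^{(m)}(k,l)\ge-G(k,l)$ for every $m$, so $g(k,l)\ge0$.
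- If $k$ is finite, $l\notin\{k-2,k\}$ and $l<s_k$, then $3g(k,l)\ge\frac1{10}-\frac1{20}$.
- If $k$ is finite, $l\notin\{k-2,k\}$ and $l\ge s_k$, then the piece $m=k$ gives $3g(k,l)\ge1-\frac1{20}$.
- If $k=\infty$, then $3g(\infty,l)\ge\frac18-\frac1{20}$.

Thus $g\ge0$, and $g(\infty,l)$ is bounded away from zero. The measures $P_\infty$ and $P_0$ differ only on the two points of Step 2, so (11) holds. The bounds (12) follow by summing over the pieces. Section 4.1 now gives part (b). ∎
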